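\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumerate}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\def\R{\mathbb{R}}
\def\e{\varepsilon}
\def\Cy{\mathcal{C}}
\def\Ex{\mathcal{E}}
\def\Di{\mathcal{D}}
\def\BB{\mathbf{B}}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\dvg}{div}
\DeclareMathOperator{\gain}{gain}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}[theorem]
\numberwithin{equation}{section}

\title[Convexity of collapsing ancient solutions]{Convexity of collapsing ancient solutions of mean curvature flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a properly embedded ancient solution of mean curvature flow in $\R^{n+1}$ whose blow-down converges smoothly to a hyperplane of multiplicity two is convex and lies in a slab. No symmetry, compactness or curvature hypothesis is needed. We deduce that every properly embedded ancient solution in a slab in $\R^3$ with entropy less than three is convex, whatever its topology, and that the same holds in $\R^4$ if the second Betti number vanishes. In every dimension, the ancient pancake is the only $O(n)$-invariant embedded ancient sphere in a slab with entropy less than four.
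\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $n\ge2$. In this paper, an \emph{ancient solution} of mean curvature flow is a family of hypersurfaces $\Sigma_t=F(\Sigma^n,t)$, $t<0$, where $F:\Sigma^n\times(-\infty,0)\to\R^{n+1}$ is a smooth family of embeddings which is proper over compact time intervals and satisfies
\[
\partial_tF=\vec H\,.
\]
The manifold $\Sigma^n$ is nonempty but need not be compact or connected, and no curvature bound is imposed.

Wang \cite{Wa} found that nonflat convex ancient solutions are of two kinds. Those of the first kind sweep out all of space and blow down to a shrinking sphere or cylinder. Those of the second, the \emph{collapsing} solutions, sweep out a slab and blow down to a hyperplane of multiplicity two. For the first kind, convexity is now known to be a consequence of the blow-down: Bamler and Lai \cite{BaLa}, following work which includes \cite{CHH}, have classified all asymptotically cylindrical ancient flows.

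The basic example of the second kind is the \emph{ancient pancake} of Bourni, Langford and Tinaglia \cite{BLT1}. It is compact, convex and $O(n)$-invariant, it lies in the slab
\[
\Omega:=\{(x,y)\in\R\times\R^n:|x|<\tfrac\pi2\}\,,
\]
and the regions it bounds exhaust $\Omega$ as $t\to-\infty$. By \cite[Theorem 1.2]{BLT1}, every compact, convex, $O(n)$-invariant ancient solution in a slab agrees with it up to a rigid motion, a time translation and a parabolic rescaling. Without the symmetry there are many further convex examples \cite{BLT2}. Convexity is a hypothesis throughout this theory. It has been derived from an entropy bound for curves, by Choi, Seo, Su and Zhao \cite{CSSZ}, and for translators in $\R^3$ under topological restrictions: see Chini \cite{Ch} for simply connected translators in slabs and \cite{GMM1,GMM2,EG} for finite genus.

We will show that, in all dimensions, the blow-down accounts for both the convexity and the slab. Call an ancient solution \emph{two-sheeted} if, for each $\e>0$ and all sufficiently negative $t$, the hypersurface $\Sigma_t/\sqrt{-t}$ agrees in the ball of radius $1/\e$ about the origin with the union of two disjoint graphs, of $C^1$ norm at most $\e$, over a hyperplane through the origin. The hyperplane may depend on $t$.

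\begin{theorem}\label{thm:main}
An ancient solution $\{\Sigma_t\}_{t<0}$ in $\R^{n+1}$ is two-sheeted if and only if the hypersurfaces $\Sigma_t$ bound convex regions contained in a fixed slab. In that case, after a rigid motion and a parabolic rescaling, either
\begin{enumerate}[\upshape(1)]
\item $\Sigma_t=\partial\Omega$ for all $t$, or
\item $\Sigma_t$ lies in $\Omega$, has positive mean curvature, and converges to $\partial\Omega$ as $t\to-\infty$, exponentially fast on compact sets.
\end{enumerate}
\end{theorem}

For solutions which are known to lie in a slab, the hypothesis on the blow-down can often be replaced by an entropy bound. We write $b_k$ for the $k$-th rational Betti number.

\begin{theorem}\label{thm:entropy}
Let $\{\Sigma_t\}_{t<0}$ be an ancient solution which lies in a slab in $\R^{n+1}$ and has entropy less than $3$, or less than $4$ if it is compact. Suppose that one of the following holds.
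\begin{enumerate}[\upshape(i)]
\item $n=2$.
\item $n=3$ and $b_2(\Sigma^3)=0$.
\item The solution is $O(n)$-invariant and $b_{n-1}(\Sigma^n)=0$.
\end{enumerate}
Then the solution is a stationary hyperplane or it is two-sheeted. In particular, $\Sigma_t$ bounds a convex region for every $t$.
\end{theorem}

These results remove convexity from the uniqueness theorem of \cite{BLT1}.

\begin{corollary}\label{cor:unique}
Let $\{\Sigma_t\}_{t<0}$ be a compact, $O(n)$-invariant ancient solution. Suppose either that it is two-sheeted, or that it is a family of topological spheres in a slab with entropy less than $4$. Then it is the ancient pancake, up to a rigid motion, a time translation and a parabolic rescaling.
\end{corollary}

Together with \cite{HIMW}, Theorem \ref{thm:entropy} also shows, with no assumption on the genus, that a connected, properly embedded translator in $\R^3$ which has entropy less than $3$ and lies in a slab parallel to its velocity is a plane, a (tilted) Grim plane or a $\Delta$-wing.

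Standard examples show that the hypotheses are needed. The catenoid has entropy $2$, and its blow-down converges to a double hyperplane smoothly away from one point, so smooth convergence cannot be relaxed in Theorem \ref{thm:main}. For $n=2$ the catenoid shows that the slab is needed in Theorem \ref{thm:entropy}. For $n\ge3$ it lies in a slab, so the topological conditions in (ii) and (iii) cannot be omitted. The pitchfork translators lie in slabs in $\R^3$ and have entropy $3$ \cite{GMM1}. The union of two pancakes in disjoint slabs has entropy $4$ (see \cite{MY} for connected stacks). We do not determine whether the symmetry in (iii) can be dropped for spheres of dimension $n\ge4$.

The main difficulty is that two-sheetedness says nothing outside the parabolic region $|y|\lesssim\sqrt{-t}$, where the sheets might be joined by necks of any size and number. We measure these by the area of $\Sigma_t$ minus that of a double hyperplane. This excess evolves well, but it has no sign, since holes reduce area. In Section \ref{sec:excess} we show that it nevertheless controls the tilt, up to a term which the flow dissipates and a term which sees only large holes. Large holes expand quickly, so they must be far away. This gives the slab (Section \ref{sec:parabolic}) and shows that the solution is close to $\partial\Omega$ outside a bounded neighbourhood of its edge (Section \ref{sec:edge}). Maximum principle arguments then give mean convexity and convexity (Section \ref{sec:convex}). Theorem \ref{thm:entropy} and Corollary \ref{cor:unique} are proved in Section \ref{sec:entropy}.

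Several ideas are borrowed. Expanding holes and one-sided minimization go back to White's work on mean convex flows \cite{Wh00}, and Lemma \ref{lem:cover} is a version of Allard's strong constancy lemma \cite{Al}. The proof of mean convexity combines the sliding method for transition fronts \cite{BeHa} with a form of Ilmanen's localized avoidance principle \cite[Appendix C]{CCMS}. The computation in Lemma \ref{lem:sum} is an analogue of Struwe's monotonicity formula \cite{St}.

\section{Entropy, holes and height}\label{sec:prelim}

We write $X=(x,y)\in\R\times\R^n$ and $\pr(X)=y$, and regard $x$ as vertical. Balls in $\R^n$ and $\R^{n+1}$ are denoted by $B_r(y)$ and $\BB_r(X)$, and $\Cy_r(y):=\R\times B_r(y)$. An omitted centre is the origin. The area measure of $\Sigma_t$ is $\mu_t$, its second fundamental form is $A$, and its unit normal is $\nu=(\nu_1,\nu')$, so that $|\nabla x|=|\nu'|$. In Sections \ref{sec:prelim}--\ref{sec:parabolic}, the constants $c,C>0$ depend only on $n$, whereas $O(\cdot)$, $o(\cdot)$ and the word `large' may depend on the solution.

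An ambient function $G$ satisfies $(\partial_t-\Delta)G=G_t-\operatorname{tr}_{\Sigma_t}D^2G$ along the flow. In particular, linear functions and $|X|^2+2nt$ are caloric. Set
\[
\rho_{X_0,t_0}(X,t):=(4\pi(t_0-t))^{-\frac n2}\,\mathrm e^{-\frac{|X-X_0|^2}{4(t_0-t)}}\,,
\]
and let $\Phi(y,s)$ be the heat kernel of $\R^n$. The \emph{entropy} is the supremum of the Gaussian density ratios $\int\rho_{X_0,t_0}\,d\mu_t$. When it is finite, area ratios are bounded and the density ratios are non-increasing in $t$, by Huisken's formula. If the solution also lies in a slab, on which $h(x)\ge0$, the weighted formula \cite[Chapter 4]{Ec} gives
\begin{equation}\label{eq:weighted}
\frac{d}{dt}\int h(x)\rho_{X_0,t_0}\,d\mu_t\le-\int h''(x)|\nu'|^2\rho_{X_0,t_0}\,d\mu_t\,.
\end{equation}

We use two theorems of White. The \emph{local regularity theorem} \cite{Wh05} provides $\e(n)>0$ such that $|A|(X,t)\le C/r$ for any smooth flow, proper in $\BB_r(X)\times[t-2r^2,t]$, whose density ratios with centres in $\BB_r(X)\times[t-r^2,t]$ and scales at most $r$ do not exceed $1+\e(n)$. The \emph{parity theorem} \cite[Theorem 3.3]{Wh09} implies the following: if sets $E_i$ converge to $E$ in $L^1_{\mathrm{loc}}$ and their reduced boundaries converge to a varifold $V$ with locally uniformly bounded first variation, then, up to an $\mathcal H^n$-null set, the multiplicity of $V$ is odd precisely on $\partial^*E$.

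\begin{lemma}\label{lem:entropy}
A two-sheeted solution has entropy $2$.
\end{lemma}
\begin{proof}
The integral of the subsolution $(4R^2-|X|^2-2nt)_+^3$ is non-increasing in time. Comparing with the time $-R^2$, we find $\mu_t(\BB_R)\le CR^n$ for all large $R\ge\sqrt{-t}$. So Huisken's formula applies, and every density ratio tends to $2$ as $t\to-\infty$.
\end{proof}

There are dimensional constants $\beta\in(0,1)$ and $\e_0\in(0,|B_1|)$ such that solutions of entropy at most $2$ have the clearing out property
\begin{equation}\label{eq:clear}
\mu_t(\BB_r(X))<\e_0r^n\quad\Longrightarrow\quad\Sigma_{t+\beta r^2}\cap\BB_{r/2}(X)=\emptyset\,.
\end{equation}
Indeed, monotonicity centred at a point of the intersection would give $1\le(4\pi\beta)^{-n/2}\e_0+2^{1+n/2}\mathrm e^{-1/(32\beta)}$. In a thin solution, such a hole expands.

\begin{lemma}\label{lem:holes}
Let $\varrho\ge r\ge40nw>0$, and suppose that $|x|\le w$ on $\Sigma_t\cap\Cy_{3\varrho}(z)$ for $t\in[s,0)$.
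\begin{enumerate}[\upshape(i)]
\item If $\Sigma_s$ misses $\Cy_{r/4}(z)$, then $\Sigma_t$ misses $\Cy_\varrho(z)$ for $t\ge s+5w\varrho$.
\item If the entropy is at most $2$ and $\mu_s(\Cy_r(z))<\e_0r^n$, then $\Sigma_t$ misses $\Cy_\varrho(z)$ for $t\ge s+r^2+5w\varrho$.
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{eq:clear}, it suffices to prove (i). On $\Sigma_t\cap\overline\Cy_{2\varrho}(z)$ consider
\[
G:=|y-z|-\frac{x^2}{w}-\min\Big\{\frac{t-s}{5w},\varrho\Big\}\,.
\]
Then $G>r/8$ when $t=s$ and when $|y-z|=2\varrho$. At a first point where $G=r/8$ we would have $|y-z|\ge5nw$ and $\nu\parallel DG$, so that $|\nu'|^2\ge\frac15$ and
\[
0\ge(\partial_t-\Delta)G\ge-\frac1{5w}-\frac{n-1}{5nw}+\frac2{5w}>0\,.
\]
So $G>r/8$ at all times.
\end{proof}

This proves the easy half of Theorem \ref{thm:main}.

\begin{corollary}\label{cor:easy}
If $\Sigma_t=\partial K_t$ for convex regions $K_t\subset\{|x|\le w\}$, then the solution is two-sheeted.
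\end{corollary}
\begin{proof}
Fix $y_0\in\pr(\Sigma_{-1})$ and set $r:=40nw$. A point $y\notin\pr(K_s)$ lies on the boundary of a ball of radius $r/4$ which misses the convex set $\pr(K_s)$. Lemma \ref{lem:holes}(i) then forces $-1<s+5w(|y-y_0|+r)$. So $\pr(K_s)$ contains a ball about $y_0$ of radius comparable to $-s$. Over this ball, $\Sigma_s$ consists of the graphs of a bounded convex and a bounded concave function. Their gradients are $O(1/|s|)$ on the ball of half the radius.
\end{proof}

We now begin on the converse.

\begin{lemma}\label{lem:height}
After a rotation, a two-sheeted solution satisfies
\begin{equation}\label{eq:height}
|x|=O\big((1+|y|+\sqrt{-t})^{1/2}\big)\quad\text{on }\Sigma_t,\text{ uniformly for }t<0\,.
\end{equation}
\end{lemma}
\begin{proof}
For a unit vector $e$, set
\[
h(R,e):=\sup_{\Sigma_{-R^2}}\frac{|X\cdot e|}{1+|X|^2/R^2}\quad\text{and}\quad h(R):=\min_eh(R,e)\,.
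\]
By hypothesis, $0<h(R)=o(R)$. The caloric functions $\pm X\cdot e-h(R,e)\big(1+R^{-2}(|X|^2+2n(t+R^2))\big)$ are negative outside a compact set, so the maximum principle yields
\begin{equation}\label{eq:forwardheight}
|X\cdot e|\le h(R,e)\big(2n+1+|X|^2/R^2\big)\quad\text{on }\Sigma_t\text{ for }t\ge-R^2\,.
\end{equation}

\begin{claim}
There is $C_1=C_1(n)\ge1$ such that, for each $M\ge2$ and all large $R$,
\[
h(R)\le C_1h(R/M)+C_1M^{-2}h(MR)\,.
\]
\end{claim}
\begin{proof}
Choose coordinates in which the vertical direction realizes $\bar h:=h(MR)$. By \eqref{eq:forwardheight}, for $-M^2R^2\le t\le-R^2/M^2$ the two sheets are graphs of functions $u^-<u^+$ over $B_{4MR}$, with $|u^\pm|\le C\bar h$ and $|Du^\pm|\le1$. Interior estimates give
\[
|Du^\pm|\le\frac{C\bar h}{MR}\quad\text{and}\quad|D^2u^\pm|+|u_t^\pm|\le\frac{C\bar h}{(MR)^2}\quad\text{on }B_{2MR}\times[-R^2,-R^2/M^2]\,.
\]
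The direction realizing $h(R/M)$ is almost vertical, so $|u^\pm(0,-R^2/M^2)|\le4h(R/M)$. Hence $|u^\pm(0,-R^2)|\le Ca$, where $a:=h(R/M)+M^{-2}\bar h$.

Now fix $t=-R^2$ and set $b:=Du^+(0)$ and $v:=u^+-u^-$. Taylor's theorem bounds both $|u^+-b\cdot y|$ and $v(y)\le v(y)+v(-y)$ by $Ca(1+|y|^2/R^2)$. So $|x-b\cdot y|\le Ca(1+|X|^2/R^2)$ on $\Sigma_t\cap\BB_{MR}$. Outside $\BB_{MR}$ the same bound follows from \eqref{eq:forwardheight} and the bound on $b$.
\end{proof}

Fix $M:=4C_1^2$ and set $h_k:=h(M^k)$. If $h_k>2C_1h_{k-1}$ for some large $k$, the claim gives $h_{k+1}\ge M^{3/2}h_k>2C_1h_k$. This persists by induction and contradicts $h_k=o(M^k)$. So $h_k=O(M^{k/2})$.

Let $e_k$ realize $h_k$. Since $\Sigma_{-M^{2k}}$ contains an almost flat disc of radius $M^k$ about the origin, \eqref{eq:forwardheight} gives $|e_k-e_{k+1}|=O(M^{-k/2})$ for a suitable choice of signs. So $e_k$ converges to some $e$, and $h(M^k,e)=O(M^{k/2})$. Take $e$ to be vertical and apply \eqref{eq:forwardheight} with $R=M^k$ comparable to $1+|X|+\sqrt{-t}$.
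\end{proof}

\section{The area excess}\label{sec:excess}

This section concerns a single hypersurface. A \emph{plate} is a set $E\subset\R^{n+1}$ of locally finite perimeter such that $E\cap\Cy_r$ is bounded for every $r$. Let $\mu_E$ be its perimeter measure, and let $Z_E\subset\R^n$ be the set of $y$ for which $E\cap\pr^{-1}(y)$ has length zero. Almost every vertical line over $\R^n\setminus Z_E$ meets $\partial^*E$ at least twice, so the area formula gives
\begin{equation}\label{eq:T}
T_E:=\pr_\#\mu_E-2\cdot1_{\R^n\setminus Z_E}\,dy\ \ge\ \pr_\#\big((1-|\nu_1|)\mu_E\big)\ \ge\ \tfrac12\pr_\#\big(|\nu'|^2\mu_E\big)\,.
\end{equation}
For a weight $\varphi=\varphi(y)\ge0$, write $T_E(\varphi):=\int\varphi\,dT_E$ and define the \emph{excess}
\[
\Ex_E(\varphi):=\int\varphi\,d\mu_E-2\int\varphi\,dy=T_E(\varphi)-2\int_{Z_E}\varphi\,dy\,.
\]
Our aim is to bound $T_E$ by $\Ex_E$, so we must control the holes $Z_E$.

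\begin{lemma}\label{lem:cover}
Suppose that the boundaries of plates $E_i$ converge in an open set to a varifold $V$, with locally uniformly bounded first variation. Suppose that $V$ is a positive multiple of the graph of a smooth function $u$ near the part of this graph over a closed ball $B$. Then $|Z_{E_i}\cap B|\to0$.
\end{lemma}
\begin{proof}
Choose a cutoff $\chi\ge0$ which is positive on the graph over $B$ and supported near it. The measures $f_i:=\pr_\#(\chi\mu_{E_i})$ converge weakly to a smooth function $f$ which is positive on $B$, and their Lebesgue densities vanish almost everywhere on $Z_{E_i}$. The vector fields $\tau_j:=(\partial_ju,e_j)$ are tangent to the graph, so $\int\chi|\tau_j\cdot\nu|\,d\mu_{E_i}\to0$. Testing the first variation with $\chi\zeta(y)\tau_j$ shows that
\[
\partial_jf_i=\dvg G_{ij}+b_{ij}\,,\quad\text{where}\quad G_{ij}:=\pr_\#\big(\chi(\tau_j\cdot\nu)\nu'\mu_{E_i}\big)
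\]
has mass tending to zero and the measures $b_{ij}$ have bounded mass.

Mollify this identity at a scale so small that $f_i\le1/i$ on all of $Z_{E_i}$ but a set of measure $1/i$. If $N$ is the Newtonian kernel, then
\[
f_i=\sum_j\partial_jN*\dvg G_{ij}+\sum_j\partial_jN*b_{ij}\,.
\]
The first sum tends to zero as a distribution, and also in measure by the weak $(1,1)$ Calder\'on--Zygmund inequality. The second is precompact in $L^1_{\mathrm{loc}}$, so it converges there to $f$. Thus $f_i\to f$ in measure on $B$, and the lemma follows.
\end{proof}

Next we show that, near a hole, either the mean curvature is appreciable or area can be saved by enlarging the plate. Set
\[
\gain(E,\Cy):=\sup\{\mu_E(\Cy)-\mu_{E\cup W}(\Cy):W\Subset\Cy\text{ of finite perimeter}\}\,.
\]

We need Wickramasekera's theorem \cite[Theorem 3.1]{Wi}. A \emph{classical singularity} of a varifold is a singular point near which the support is a finite union of $C^{1,\alpha}$ hypersurfaces-with-boundary, meeting only along a common $C^{1,\alpha}$ boundary. Let $\mathcal S$ be the class of stationary integral $n$-varifolds in a ball of $\R^{n+1}$ which have stable regular part and no classical singularities. Members of $\mathcal S$ are smooth outside a set of dimension at most $n-7$. A sequence in $\mathcal S$ with bounded mass subconverges to a member of $\mathcal S$, smoothly away from the singular set of the limit.

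\begin{lemma}\label{lem:nohole}
There is $\delta=\delta(n)\in(0,1)$, and for each $\eta\in(0,\frac12)$ a constant $\gamma=\gamma(n,\eta)>0$, with the following property. If a plate $E$ has generalized mean curvature $H\in L^2(\mu_E)$ in $\Cy_4$, and if $T_E(B_4)\le\delta$ and $|Z_E\cap B_1|=\eta|B_1|$, then
\[
\int_{\Cy_4}H^2\,d\mu_E>\gamma\quad\text{or}\quad\gain(E,\Cy_4)>\gamma\,.
\]
\end{lemma}
\begin{proof}
Choose $\delta$ so that the following holds: if $V\in\mathcal S$ in $\BB_3$ has $0\in\spt V$, mass at most $2|B_4|+1$ and $\int|\nu'|^2\,d\|V\|\le2\delta$, then $\reg V$ contains a smooth graph over $B_{5/2}$. This is possible by the compactness theorem, since a member of $\mathcal S$ with $\nu'\equiv0$ is a locally finite union of horizontal discs.

Suppose that no $\gamma$ exists, and take plates $E_i$ for which both quantities tend to zero. Their measures $\mu_i$ satisfy $\mu_i(\Cy_1)\ge|B_1|$ and $\mu_i(\Cy_4)\le2|B_4|+1$. By the Besicovitch covering theorem, for large $i$ there is $X_i\in\partial^*E_i\cap\Cy_1$ such that $\int_{\BB_s(X_i)}|H|\,d\mu_i\le\mu_i(\BB_s(X_i))$ for all $s\le1$. The monotonicity formula \cite[\S17]{Si} gives $\mu_i(\BB_s(X_i))\ge cs^n$ for such $s$.

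After vertical translations and passage to a subsequence, $X_i\to X_\infty$, $E_i\to E$ in $L^1_{\mathrm{loc}}(\Cy_4)$, and, by Allard's compactness theorem, the boundaries converge to a stationary integral varifold $V$ in $\Cy_4$ with $X_\infty\in\spt V$. It suffices to prove that $V\in\mathcal S$ in $\BB_3(X_\infty)$. For then $\reg V$ contains a graph over a neighbourhood of $\overline B_1$, and Lemma \ref{lem:cover} contradicts $|Z_{E_i}\cap B_1|=\eta|B_1|$.

Off $\spt V$, the function $1_E$ is locally constant. Let $U$ be the open set where it vanishes. Let $0\le\zeta\le1$ be a Lipschitz function with compact support in $\Cy_4$. Using the sets $W=\{\zeta>s\}$ as competitors and integrating in $s$ gives $\int\zeta\,d\mu_i\le\int_{E_i^c}|D\zeta|+\gain(E_i,\Cy_4)$. Hence
\begin{equation}\label{eq:onesided}
\int\zeta\,d\|V\|\le\int_U|D\zeta|\,.
\end{equation}
Taking $\zeta=(1-\operatorname{dist}(\cdot,Q)/s)_+$, we obtain, for compact $Q\subset\Cy_4$,
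\begin{equation}\label{eq:minkowski}
\|V\|(Q)\le\liminf_{s\to0}s^{-1}\big|U\cap\{0<\operatorname{dist}(\cdot,Q)<s\}\big|\,.
\end{equation}

At a regular point, let $m\ge1$ be the multiplicity of $V$ and let $k$ be the number of sides of $\spt V$ which lie in $U$. Taking $Q$ to be a small disc in $\spt V$ gives $m\le k\le2$. If $k=2$, then $m$ is even by the parity theorem. So $m=k$.

Let $\xi\ge0$ be a smooth function supported in the interior of a compact smooth domain $S\subset\reg V$. Apply \eqref{eq:minkowski} to the set of points $X+\sigma\nu$, where $X\in S$, $0\le\sigma\le\e\xi(X)$ and $\nu$ is any unit normal pointing into $U$. We find that the normal graphs of $\e\xi$ on the sides in $U$ have total area at least $\|V\|(S)$, with equality when $\e=0$. So the second variation is nonnegative, and $\reg V$ is stable.

Finally, suppose that $V$ has a classical singularity. By the Hopf boundary point lemma, the sheets have distinct tangent half-hyperplanes there. There are at least three of them, since otherwise stationarity would make the point regular. Stationarity then implies that each wedge between consecutive half-hyperplanes has angle less than $\pi$. The inequalities \eqref{eq:onesided} and \eqref{eq:minkowski} pass to the tangent cone, and some wedge belongs to $U$. Let $m_1,m_2$ be the multiplicities of its faces. Let $Q$ be the product of $[0,\ell]^{n-1}$ with the isosceles triangle in this wedge which has legs of length $1$ on the faces. The base has length $a<2$. Since $m=k$ on each face, letting $\ell\to\infty$ in \eqref{eq:minkowski} gives
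\[
m_1+m_2\le a+(m_1-1)+(m_2-1)\,,
\]
which is absurd.
\end{proof}

We can now prove the key estimate.

\begin{proposition}\label{prop:coercive}
There are dimensional constants $c,C,\gamma_0>0$ with the following property. Let $K$ be a plate whose boundary is smooth and has entropy at most $2$. Let $r>0$, and let $\varphi(y)>0$ be smooth, integrable with respect to $dy$ and $\mu_K$, and such that $|D\log\varphi|\le c/r$. Set
\[
O:=\big\{z\in\R^n:\mu_K(\Cy_r(z))<\e_0r^n\ \text{ or }\ \partial K\cap\Cy_{2r}(z)\not\subset\{|x|\le\gamma_0r\}\big\}\,.
\]
Then
\[
c\,T_K(\varphi)\le\Ex_K(\varphi)+Cr^2\int\varphi H^2\,d\mu_K+C\int_O\varphi\,dy\,.
\]
\end{proposition}
\begin{proof}
Scale so that $r=20$. Set $\sigma:=\sup|D\log\varphi|$, which we may take as small as we like, and $\Di:=\int\varphi H^2\,d\mu_K$. Define $\eta$ by $20^n|B_1|\eta=\delta/32$, let $\gamma$ be given by Lemma \ref{lem:nohole}, and set
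\[
Y:=\{z:|Z_K\cap B_{20}(z)|\ge\eta|B_1|\}\,.
\]

If $\gamma_0$ is small, then $\int_{\Cy_{40}(z)}H^2\,d\mu_K\ge\gamma_0$ for every $z\in Y\setminus O$. Otherwise, letting $\gamma_0\to0$, we would obtain plates whose boundaries converge to a nonzero stationary varifold supported in $\{0\}\times B_{40}$. By the constancy theorem this is a multiple of the disc, which contradicts Lemma \ref{lem:cover}. Integrating in $z$ gives
\begin{equation}\label{eq:Y}
\int_Y\varphi\,dy\le\int_O\varphi\,dy+C\Di\,.
\end{equation}

Fix a large $\varrho$. Let $K'$ minimize $\int\varphi\,d\mu_{K'}$ among plates containing $K$ and equal to $K$ outside $\Cy_\varrho$. A minimizer exists, since truncating by horizontal hyperplanes beyond $K\cap\Cy_{\varrho+1}$ does not increase the weighted area. In $\Cy_\varrho$, the set $K'$ solves the obstacle problem for area in the metric $\varphi^{2/n}|dX|^2$, with smooth obstacle. So $\partial K'$ is $C^{1,1}$ near $\partial K$ \cite[Theorem 1.3]{HI} and is stationary for the weighted area away from $\partial K$. Its Euclidean mean curvature therefore equals that of $\partial K$ almost everywhere on the contact set and is bounded by $\sigma|\nu'|$ elsewhere. By \eqref{eq:T},
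\begin{equation}\label{eq:hull}
\int_{\Cy_\varrho}\varphi H^2\,d\mu_{K'}\le\Di+2\sigma^2T_{K'}(\varphi)\,.
\end{equation}

\begin{claim}
Let $b$ be the integral of $\varphi$ over $Y\cup(\R^n\setminus B_{\varrho-4})$. For both $E=K$ and $E=K'$,
\[
\int_{Z_E}\varphi\,dy\le\tfrac18T_E(\varphi)+C\int_{\Cy_\varrho}\varphi H^2\,d\mu_E+C\big(\Ex_E(\varphi)-\Ex_{K'}(\varphi)\big)+b\,.
\]
\end{claim}
\begin{proof}
Note that $Z_E\subset Z_K$. For each density point $y\in B_{\varrho-4}\setminus Y$ of $Z_E$, let $s(y)$ be the largest $s\le20$ with $|Z_E\cap B_s(y)|\ge\eta|B_s|$. Then $s(y)<1$, and equality holds at this radius. By Vitali's lemma there are disjoint balls $B_{4s_j}(y_j)$, where $s_j=s(y_j)$, such that the balls $B_{20s_j}(y_j)$ cover all these points. For small $\sigma$, the maximality of $s_j$ gives
\[
I_j:=\int_{Z_E\cap B_{20s_j}(y_j)}\varphi\,dy\le\frac\delta{16}\varphi(y_j)s_j^n\,.
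\]
If $T_E(B_{4s_j}(y_j))>\delta s_j^n$, then $I_j\le\frac18\int_{B_{4s_j}(y_j)}\varphi\,dT_E$. Otherwise we apply Lemma \ref{lem:nohole} in $\Cy^j:=\Cy_{4s_j}(y_j)$. Its first alternative gives $I_j\le C\int_{\Cy^j}\varphi H^2\,d\mu_E$. Its second gives a set $W_j\Subset\Cy^j$ whose addition to $E$ saves area $\gamma s_j^n$. Since $\mu_E(\Cy^j)\le Cs_j^n$, it saves weighted area at least $(\gamma-C\sigma)\varphi(y_j)s_j^n\ge I_j/C$. The union of $E$ with finitely many of the $W_j$ is a competitor for $K'$, so these savings add up to at most $\Ex_E(\varphi)-\Ex_{K'}(\varphi)$. Now sum over $j$.
\end{proof}

For $E=K'$ and $\sigma$ small, the claim and \eqref{eq:hull} give $\int_{Z_{K'}}\varphi\,dy\le\frac14T_{K'}(\varphi)+C\Di+b$. Hence $\Ex_{K'}(\varphi)\ge-C(\Di+b)$. Inserting this in the claim for $E=K$ yields
\[
T_K(\varphi)=\Ex_K(\varphi)+2\int_{Z_K}\varphi\,dy\le\tfrac14T_K(\varphi)+C'\Ex_K(\varphi)+C(\Di+b)
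\]
for a dimensional constant $C'>0$. Let $\varrho\to\infty$ and use \eqref{eq:Y}.
\end{proof}

\section{The parabolic region}\label{sec:parabolic}

In this section we consider ancient solutions with the following property.
\begin{enumerate}
\item[(A)] The entropy is at most $2$, the bound \eqref{eq:height} holds, each $\Sigma_t$ bounds a closed plate $K_t$, and $\Sigma_t$ meets $\Cy_{\sqrt{-t}}$ for all sufficiently negative $t$.
\end{enumerate}
By Lemmas \ref{lem:entropy} and \ref{lem:height}, two-sheeted solutions satisfy (A) after a rotation. Indeed, the points far above $\Sigma_t$ and those far below are on the same side of it, since they are separated by two sheets when $t$ is very negative. From now on $\nu$ points out of $K_t$.

We write $T_t$, $\Ex_t$ and $O_t$ for the objects of Section \ref{sec:excess} associated with $K_t$. The set $O_t$ depends on a radius $r$. We use the weights
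\[
\varphi_{R,y_0}(y):=\exp\Big(-\sqrt{1+|y-y_0|^2/R^2}\Big)\,,\qquad\varphi_R:=\varphi_{R,0}\,.
\]

\begin{lemma}\label{lem:energy}
Let $\varphi=\varphi_{R,y_0}$ with $R\ge Cr$, and let $t_1\le t'<t''<t_2<0$ with $t_2-t_1\le16R^2$. If $\int_{O_t}\varphi\,dy\le b$ for all $t\in[t_1,t_2]$, then
\[
\int_{t'}^{t''}T_t(\varphi)\,dt\le C(t''-t'+r^2)\Big(\Ex_{t_1}(\varphi)_++b+R^n\mathrm e^{-c(t_2-t'')/r^2}\Big)\,.
\]
\end{lemma}
\begin{proof}
Set $\Di:=\int\varphi H^2\,d\mu_t$ and $E(t):=\Ex_t(\varphi)+Cb$, so that Proposition \ref{prop:coercive} gives $cT_t(\varphi)\le E+Cr^2\Di$. Since area ratios are bounded, a cutoff argument shows that $E$ is absolutely continuous, with
\[
E'=\int\big(\vec H\cdot D\varphi-\varphi H^2\big)\,d\mu_t\le-\frac\Di2+\frac{T_t(\varphi)}{R^2}\le-\frac\Di4+\frac E{cR^2}\,.
\]
Hence $E\le CE(t_1)_+$ on $[t_1,t_2]$. Where $E<0$ we have $\Di\ge-E/(Cr^2)$ and so $E'\le E/(4Cr^2)$. A negative value of $E$ therefore grows exponentially. Since $E(t_2)\ge-2\int\varphi\,dy=-CR^n$, it follows that
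\[
E(t'')\ge-CR^n\mathrm e^{-c(t_2-t'')/r^2}\,.
\]
Integrating the inequality for $E'$ now bounds $\int_{t_1}^{t''}\Di\,dt$, and integrating $cT_t(\varphi)\le E+Cr^2\Di$ completes the proof.
\end{proof}

Define
\[
f(R):=R^{-n}\min_{-2R^2\le t\le-R^2}\Ex_t(\varphi_R)_+\quad\text{and}\quad\bar f(R):=f(R)+\mathrm e^{-R^{1/9}}\,.
\]
Since $\Ex_t\le T_t$,
\begin{equation}\label{eq:fT}
f(R)\le R^{-n-2}\int_{-2R^2}^{-R^2}T_t(\varphi_R)\,dt\,.
\end{equation}
The function $s\mapsto\exp(-\sqrt{1+s})$ is completely monotone, so $\exp(-\sqrt{1+|X|^2/R^2})$ is a positive superposition of Gaussians. By the entropy bound, its integral over $\Sigma_t$ is at most $2\int\varphi_R\,dy$. As it dominates $(1-|x|/R)\varphi_R$, we obtain
\begin{equation}\label{eq:apriori}
\Ex_t(\varphi_R)\le\frac1R\int|x|\varphi_R\,d\mu_t\,,\quad\text{and so}\quad f(R)=O(R^{-1/2})\,.
\end{equation}

Fix $r_0:=\max\{20n\pi,\pi/\gamma_0\}$.

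\begin{lemma}\label{lem:far}
Let $R$ be large and let $r=R^{3/4}$. If the solution lies in $\overline\Omega$, we may take $r=r_0$ instead. Then $O_t$ misses $B_{R^{9/8}}$ for $-2R^2\le t\le-\frac12R^{15/8}$, and
\begin{equation}\label{eq:far}
\int_{t'}^{t''}T_t(\varphi_R)\,dt\le C(t''-t'+r^2)R^n\bar f(R)\quad\text{for}\quad-R^2\le t'<t''\le-R^{15/8}\,.
\end{equation}
\end{lemma}
\begin{proof}
For $t\ge-2R^2$ we have $|x|\le w$ on $\Sigma_t\cap\Cy_{7R^{9/8}}$, where $w=R^{5/8}$ in the first case and $w=\pi/2$ in the second. So a point $z\in O_t\cap B_{R^{9/8}}$ satisfies $\mu_t(\Cy_r(z))<\e_0r^n$. By Lemma \ref{lem:holes}(ii) with $\varrho=2R^{9/8}$, the solution would then miss $\Cy_R$ at time $-\frac14R^{15/8}$, contrary to (A). Now apply Lemma \ref{lem:energy} with $t_2=-\frac12R^{15/8}$ and $b=CR^n\exp(-\frac12R^{1/8})$.
\end{proof}

For $M\ge4$, call a scale $R$ \emph{$M$-regular} if, for all $t\in[-R^2,-R^2/M^2]$, the hypersurface $\Sigma_t\cap\Cy_R$ consists of the graphs of two functions $u^-<u^+$ on $B_R$ with $|Du^\pm|\le1$. In that case $dT_t=\sum_\pm(\sqrt{1+|Du^\pm|^2}-1)\,dy$ on $B_R$. The derivatives of $u^\pm$ solve uniformly parabolic equations in the interior, whose coefficients are controlled by the estimates of \cite{EH}. So, for large $M$-regular $R$, the local maximum estimate and \eqref{eq:far} give
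\begin{equation}\label{eq:grad}
|Du^\pm|^2\le C\bar f(R)\quad\text{on}\quad B_{R/2}\times[-R^2/2,-R^2/M^2]\,.
\end{equation}
It is essential that $C$ does not depend on $M$.

\begin{lemma}\label{lem:decay}
There is a power of two, $M_0=M_0(n)\ge4$, with the following property. If the set of $k\in\mathbb N$ for which $M_0^k$ is $M_0$-regular has density one, then $f(R)=O(R^{-N})$ for every $N$.
\end{lemma}
\begin{proof}
Fix $M\ge4$ and let $R$ be large. By \eqref{eq:fT} and \eqref{eq:far},
\[
f(R/M)\le C_2M^{n+2}\bar f(R)
\]
for some $C_2=C_2(n)\ge1$. If $R$ is $M$-regular, we split $T_t(\varphi_{R/M})$ into two parts. On $B_{R/2}$ we use \eqref{eq:grad}. Outside $B_{R/2}$ we use $\varphi_{R/M}\le\mathrm e^{(3-M)/2}\varphi_R$ and \eqref{eq:far}. After increasing $C_2$, this gives
\[
f(R/M)\le C\big(1+M^{n+2}\mathrm e^{-M/2}\big)\bar f(R)\le C_2\bar f(R)\,.
\]

Now take $M=M_0\ge C_2^4$, and let $i_j=o(j)$ be the number of $l\le j$ for which $M^l$ is not $M$-regular. For large $k$ and $j>k$, iteration gives
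\[
f(M^k)\le M^{j/4+(n+2)i_j}f(M^j)+\sum_{l>k}M^{(n+3)(l-k)}\exp(-M^{l/9})\,.
\]
By \eqref{eq:apriori}, the first term tends to zero as $j\to\infty$. This proves the claim for $R=M^k$. For other $R$, use \eqref{eq:fT}, and \eqref{eq:far} at a scale $M^k\in[2R,2MR]$.
\end{proof}

\begin{proposition}\label{prop:slab}
After a rigid motion and a parabolic rescaling, a two-sheeted solution lies in $\overline\Omega$, and
\begin{equation}\label{eq:limit}
\lim_{t\to-\infty}\int h(x)\rho_{X_0,t_0}\,d\mu_t=h(\tfrac\pi2)+h(-\tfrac\pi2)
\end{equation}
for every continuous $h$ and every $(X_0,t_0)$.
\end{proposition}
\begin{proof}
For each $M$, all large scales are $M$-regular. By Lemma \ref{lem:decay}, \eqref{eq:grad} and interior estimates, $|Du^\pm|+|u^\pm_t|=O(|t|^{-2})$ in each region $|y|\le M\sqrt{-t}$. So, as $t\to-\infty$, the functions $u^\pm$ converge to constants $a^\pm$, uniformly in each such region. Set
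\[
k(R):=\sup_{\Sigma_{-R^2}}\frac{(x-a^+)_+}{1+|X|^2/R^2}=O(R^{1/2})\,.
\]
As in \eqref{eq:forwardheight}, $x-a^+\le k(R)(2n+1+|X|^2/R^2)$ for $t\ge-R^2$. Using this at the scale $MR$ where $|X|\ge MR$, and the convergence of $u^\pm$ where $|X|\le MR$, we find
\[
k(R)\le(2n+2)M^{-2}k(MR)+o(1)\,.
\]
Fix $M$ with $M^{3/2}\ge4n+4$. Iteration then gives $k(R)\to0$, so $x\le a^+$ on the whole solution. Similarly $x\ge a^-$. As there are two sheets, $a^-<a^+$, and we may normalize so that $a^\pm=\pm\pi/2$.
\end{proof}

\section{The edge region}\label{sec:edge}

From now on, constants may depend on the solution. We take $r=r_0$, so that, for solutions in $\overline\Omega$,
\[
O_t=\{z:\mu_t(\Cy_{r_0}(z))<\e_0r_0^n\}\,.
\]
The \emph{translates} of the solution by points $(y_i,t_i)$ are the flows $\{\Sigma_{t_i+t}-(0,y_i)\}_{t\le0}$. We say that they converge to $\partial\Omega$ if they do so smoothly, with multiplicity one, on compact subsets of $\R^{n+1}\times(-\infty,0]$.

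\begin{lemma}\label{lem:smooth}
Suppose that a solution in $\overline\Omega$ satisfies {\upshape(A)} and \eqref{eq:limit}. Suppose that its translates by $(y_i,t_i)$ eventually miss each compact subset of $\Omega\times(-\infty,0]$, and that $y_i\notin O_{t_i-L}$ for a fixed $L\ge0$. Then the translates converge to $\partial\Omega$.
\end{lemma}
\begin{proof}
By \eqref{eq:weighted} and \eqref{eq:limit},
\[
\int\Big(\frac12\pm\frac x\pi\Big)\rho_{X_0,t_0}\,d\mu_t\le1
\]
for all centres and all times. On compact sets, the translates accumulate only on $\partial\Omega$, and on each of its components one of the two weights equals $1$. So their density ratios at a small fixed scale, and hence at all smaller scales, are eventually less than $1+\e(n)$. By the local regularity theorem, a subsequence converges smoothly to a stationary union of components of $\partial\Omega$, each with multiplicity one. The number of components is even, since $K_t$ is a plate. It is not zero, since $y_i\notin O_{t_i-L}$.
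\end{proof}

For the rest of this section and the next, the solution is two-sheeted and normalized as in Proposition \ref{prop:slab}. We measure distance from its edge by the \emph{depth}
\[
d(y,t):=\inf\{s-t+8|y-z|:s<0,\ z\in O_s\}\,.
\]
Set $L_0:=r_0^2+8r_0$. Since $5\pi/2<8$, Lemma \ref{lem:holes}(ii) with $\varrho=|y-z|+r_0$ shows that
\begin{equation}\label{eq:empty}
d(y,t)<-L_0\quad\Longrightarrow\quad K_t\cap\Cy_{r_0}(y)=\emptyset\,.
\end{equation}
In particular $d>-\infty$. So either $d\equiv+\infty$, or $d$ is finite, $8$-Lipschitz in $y$, and satisfies $\partial_td=-1$. Note also that $d(\cdot,t)\le0$ on $O_t$.

\begin{lemma}\label{lem:deep}
Suppose that $d(\cdot,t_i)\ge-L$ on $B_{R_i}(y_i)$, where $L\ge0$ is fixed and $R_i\to\infty$. Then the translates by $(y_i,t_i)$ converge to $\partial\Omega$. In particular, this holds if $d(y_i,t_i)\to\infty$.
\end{lemma}
\begin{proof}
Consider any $(y_0,t_0)$ with $t_0<0$ and $d(y_0,t_0)\ge0$, and set
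\[
J(R):=R^{-n-2}\int_{t_0-4R^2}^{t_0-R^2}T_t(\varphi_{R,y_0})\,dt\,.
\]
For $t\le t_0-R^2/2$, the set $O_t$ lies outside $B_{R^2/16}(y_0)$. Apply Lemma \ref{lem:energy} with $t_2=t_0-R^2/2$ and $b=CR^n\mathrm e^{-R/32}$, and average over $t_1\in[t_0-16R^2,t_0-4R^2]$. This gives
\[
J(R)\le CJ(2R)+C\mathrm e^{-cR}\quad\text{for }R\ge Cr_0\,,
\]
with dimensional constants. By Lemma \ref{lem:decay} and \eqref{eq:far}, $J$ decays faster than any power. So iteration yields $J(R)\le C\mathrm e^{-cR}$, with constants independent of $(y_0,t_0)$. Applying \eqref{eq:weighted} and \eqref{eq:limit} to $q:=\pi^2/4-x^2$, we conclude that
\[
\int q\,\rho_{(0,y_0),t_0}\,d\mu_{t_0-R^2}\le C\sum_{k\ge0}(2^kR)^2J(2^kR)\le C\mathrm e^{-cR}\,.
\]

We use this with $t_0=t_i-L$ and all $y_0\in B_{R_i}(y_i)$. By \eqref{eq:clear}, for each $\e>0$ and all $\ell\ge\ell(\e)$, the hypersurface $\Sigma_{t_i-\ell}$ misses $\{|x|\le\frac\pi2-\e\}\times B_{R_i}(y_i)$. Any given time slice of the ancient pancake, scaled to have width $\pi-2\e$ and centred at $(0,y_i)$, lies in this set for large $i$. Take a very old slice and apply the avoidance principle. Since $\e$ and $\ell$ are arbitrary, the translates eventually miss each compact subset of $\Omega\times(-\infty,0]$. As $y_i\notin O_{t_i-L-1}$, Lemma \ref{lem:smooth} applies.
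\end{proof}

If $d\equiv+\infty$, then Lemma \ref{lem:deep}, applied to a constant sequence, shows that $\Sigma_t=\partial\Omega$ for all $t$. \emph{We assume from now on that $d$ is finite.} By Lemma \ref{lem:deep}, there is $L_1>0$ such that, over $\{d>L_1\}$, the solution consists of two graphs
\[
x=\pm\big(\tfrac\pi2-g^\pm(y,t)\big)\,,\qquad g^\pm+|Dg^\pm|+|D^2g^\pm|\le1\,.
\]
Moreover, $g^\pm$ and all its derivatives tend to zero uniformly as $d\to\infty$. At bounded depth, by contrast, the solution keeps away from $\partial\Omega$.

\begin{lemma}\label{lem:shallow}
For each $L>0$ there is $c(L)>0$ such that $|x|\le\frac\pi2-c(L)$ at all points of $K_t$ with $d(y,t)\le L$.
\end{lemma}
\begin{proof}
We first claim that there is $R=R(L)$ such that, whenever $d(y,t)\le L$, some $y'\in B_R(y)$ has $d(y',t)\le-L_0-2$. Suppose that this fails for points $(y_i,t_i)$ and radii $R_i\to\infty$. Choose $z_i\in O_{s_i}$ with $s_i+8|y_i-z_i|\le t_i+L+1$. Points $y'$ of the segment from $y_i$ to $z_i$ have $d(y',t_i)\le L+1-8|y'-y_i|$, so $|y_i-z_i|$ is bounded. Also $d(\cdot,s_i)\ge-L_0-L-3$ on $B_{R_i}(y_i)$. By Lemma \ref{lem:deep}, the translates by $(z_i,s_i)$ converge to $\partial\Omega$, which contradicts $z_i\in O_{s_i}$.

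By \eqref{eq:empty}, the solution misses $\Cy_{r_0}(y')$ at the times $t-1+s$, $0\le s\le1$. On $\{|z-y'|\ge r_0\}$ set
\[
\psi(z,s):=\Phi(z-y',s)-a(1+s)\,,
\]
where $a=a(L)>0$ is so small that $\psi(\cdot,1)\ge a$ in $B_R(y')$. This function has bounded derivatives, and it is negative when $s=0$ or $|z-y'|$ is large. Suppose that $G:=\frac\pi2\mp x-\e\psi$ has a first zero on the solution. There $|\nu'|\le C\e$, so
\[
0\ge(\partial_t-\Delta)G=\e\big(a-D^2\psi(\nu',\nu')\big)\ge\e(a-C\e^2)\,.
\]
This is false for small $\e=\e(L)$. So $G>0$, and we may take $c(L)=\e a$.
\end{proof}

These two facts determine the signs of the curvatures at large depth.

\begin{lemma}\label{lem:signs}
There are $L_2>L_1$ and $c>0$ such that $g_t^\pm\ge cg^\pm>0$, and hence $H\ge cg^\pm/2$, on $\{d\ge L_2\}$. Moreover, the smallest principal curvature $\kappa_1$ satisfies $\liminf_{d\to\infty}\kappa_1/H\ge0$.
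\end{lemma}
\begin{proof}
Let $g=g^\pm$, which is positive by Lemma \ref{lem:shallow}. In this proof, $\Delta$ is the Laplacian of $\R^n$. Since $|D^2g|\le1$, the equation for graphs gives $|g_t-\Delta g|\le|Dg|^2$. So $\mathrm e^g-1$ is a subsolution of the heat equation and $1-\mathrm e^{-g}$ is a supersolution. For $|\xi|\le1$ and $\sigma\ge0$, consider on $\{d\ge L_1+9\}$ the subsolution
\[
v:=\mathrm e^{g(y+\xi,t-\sigma)}-1-\Lambda_\sigma\big(1-\mathrm e^{-g(y,t)}\big)\,.
\]
By Lemmas \ref{lem:deep} and \ref{lem:shallow}, we can choose bounded constants $\Lambda_\sigma$, tending to zero as $\sigma\to\infty$, such that $v\le0$ where $d\le L_1+10$. Then $v_+$, extended by zero, is a bounded subsolution on $\R^n\times(-\infty,0)$. Its Gaussian averages tend to zero as $t\to-\infty$, since $d\to\infty$ in parabolic regions. So $v_+\equiv0$, and
\begin{equation}\label{eq:harnack}
g(y+\xi,t-\sigma)\le\Lambda_\sigma\,g(y,t)\quad\text{whenever }d(y,t)\ge L_1+9\,.
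\end{equation}
Fix $\sigma_0>0$ with $\Lambda_{\sigma_0}\le\frac12$.

Let $d(y_i,t_i)\to\infty$. By \eqref{eq:harnack} and interior estimates, the functions $g(y_i+y,t_i+t)/g(y_i,t_i)$ subconverge smoothly on $\R^n\times(-\infty,0]$ to a solution $\hat g$ of the heat equation with
\[
0\le\hat g\le C\mathrm e^{C|y|}\,,\qquad\hat g(0,0)=1\,,\qquad\hat g(0,-\sigma_0)\le\tfrac12\,.
\]
We recall why such a function is convex in $y$. For each $S>0$ we have $\hat g(\cdot,t)=\Phi(\cdot,S)*\hat g(\cdot,t-S)$, so $\mathrm e^{|y|^2/4S}\hat g(y,t)$ is a positive superposition of the convex functions $\mathrm e^{y\cdot z/2S}$. Now let $S\to\infty$.

It follows that $\hat g_t=\Delta\hat g\ge0$. The same argument then applies to $\hat g_t$ and gives $\hat g_{tt}\ge0$. Hence $\hat g_t(0,0)\ge1/(2\sigma_0)$ and $D^2\hat g(0,0)\ge0$. Both assertions follow, because $H=g_t/\sqrt{1+|Dg|^2}$ and $A=D^2g/\sqrt{1+|Dg|^2}$.
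\end{proof}

\section{Convexity}\label{sec:convex}

We now carry the signs obtained in Lemma \ref{lem:signs} out to the edge. This is possible because, backwards in time, the edge recedes linearly, while diffusion acts only over parabolic distances.

Fix $\ell>0$ such that $\ell-8\sqrt{1+(2n+1)\ell}\ge L_0+L_2+8$. Given $X_0\in\Sigma_{t_0}$, set
\[
\psi(X,t):=1-|X-X_0|^2+(2n+1)(t_0-t)\quad\text{for }t\in[t_0-\ell,t_0]\,.
\]
Then $(\partial_t-\Delta)\psi=-1$, and $\psi$ and $|D\psi|$ are bounded on $\{\psi\ge0\}$ in terms of $\ell$. If $X_0$ has depth at most $L$, then by \eqref{eq:empty}
\begin{equation}\label{eq:support}
L_2+8\le d\le L+2\ell\quad\text{on }\{\psi\ge0\}\text{ at time }t_0-\ell\,.
\end{equation}

\begin{proposition}\label{prop:meanconvex}
For all $t<0$ and $\tau>0$,
\begin{equation}\label{eq:nested}
K_t\subset\operatorname{int}K_{t-\tau}\,.
\end{equation}
Moreover, for each $L$, the mean curvature has a positive lower bound on $\{d\le L\}$.
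\end{proposition}
\begin{proof}
By Lemma \ref{lem:signs}, points of $K_t$ of depth at least $L_2$ lie in $\operatorname{int}K_{t-\tau}$ for all $\tau>0$. The other points of $K_t$ have $|x|\le\frac\pi2-c(L_2)$ and $d(y,t-\tau)\ge\tau-L_0$. So \eqref{eq:nested} holds for all $t$ once $\tau$ is large. Let $\tau_*\ge0$ be the least number such that it holds for all $t$ and all $\tau>\tau_*$, and suppose that $\tau_*>0$.

\begin{claim}
There is $\e\in(0,1)$ such that $\operatorname{dist}(X_0,\Sigma_{t_0-\tau})\ge\e$ whenever $\tau>\tau_*$ and $X_0\in\Sigma_{t_0}$ has depth at most $L_2+8$.
\end{claim}
\begin{proof}
For $X\in\Sigma_t$ and $Y\in\Sigma_{t-\tau}$, set $Z:=|X-Y|-\e\psi(X,t)_+^2$. At time $t=t_0-\ell$, on $\{\psi\ge0\}$, Lemmas \ref{lem:shallow} and \ref{lem:signs} and \eqref{eq:support} give
\[
g^\pm(y,t)-g^\pm(y,t-\tau)\ge(1-\mathrm e^{-c\tau_*})\,c(L_2+8+2\ell)\,.
\]
The graphs have slope at most one, so $Z>0$ at this time if $\e$ is small, independently of $X_0$, $t_0$ and $\tau$.

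Suppose that $Z$ has a first zero at $(X,Y,t)$ with $t\le t_0$. The two flows are disjoint, so $\psi>0$ there. The vector $\omega:=(X-Y)/|X-Y|$ is normal at $Y$, and its tangential part at $X$ has length $\sin\alpha=2\e\psi|\nabla\psi|$, where $0\le\alpha\le\frac\pi2$. Choose orthonormal tangent bases $e_j$ at $X$ and $e_j'$ at $Y$ with $e_j=e_j'$ for $j<n$ and $e_n=\cos\alpha\,e_n'+\sin\alpha\,\omega$. Let $Z_{jj}\ge0$ be the second derivative of $Z$ as $X$ and $Y$ move along the geodesics with velocities $e_j$ and $e_j'$. The mean curvature terms cancel in the following expression, and we obtain
\[
0\ge\partial_tZ-\sum_jZ_{jj}=-\e(\partial_t-\Delta)\psi^2-\frac{(1-\cos\alpha)^2}{|X-Y|}\ge2\e\psi-16\e^3\psi^2|\nabla\psi|^4\,.
\]
The right side is positive if $\e$ is small in terms of $\ell$. So $Z>0$ at time $t_0$, which proves the claim.
\end{proof}

Let $X\in K_t$ have depth at most $L_2$ and let $\tau>\tau_*$. Any segment from $X$ to $\Sigma_{t-\tau}$ meets $\Sigma_t$, so the claim gives $\BB_\e(X)\subset K_{t-\tau}$. By comparison with shrinking spheres, $X\in\operatorname{int}K_{t-\tau'}$ for all positive $\tau'\in(\tau-\e^2/2n,\tau]$. This contradicts the minimality of $\tau_*$, and \eqref{eq:nested} is proved.

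In particular $H\ge0$, so $(\partial_t-\Delta)H=|A|^2H\ge0$. Let $X_0\in\Sigma_{t_0}$ have depth at most $L$. By \eqref{eq:support} and Lemmas \ref{lem:shallow} and \ref{lem:signs}, there is $a=a(L)>0$ such that $H\ge a\psi$ at time $t_0-\ell$. The maximum principle on $\{\psi\ge0\}$ gives $H(X_0,t_0)\ge a$.
\end{proof}

The lower bound on $H$ provides a useful reaction term when we divide by $H$ minus a constant, in the spirit of the interior estimates of \cite{EH}.

\begin{proposition}\label{prop:convex}
$A\ge0$ everywhere.
\end{proposition}
\begin{proof}
Fix $\e>0$ and set $p:=-\kappa_1-\e H$. By Lemma \ref{lem:signs}, the depth is bounded on $\{p>0\}$. So, by Proposition \ref{prop:meanconvex}, $H\ge2a$ there for some $a>0$. Set $W:=H-a$, and let $Q:=p/W$ where $p>0$ and $Q:=0$ elsewhere. Given $X_0\in\Sigma_{t_0}$ and $R>0$, set
\[
\chi:=\big(1-R^{-2}(|X-X_0|^2+t_0-t)\big)_+\quad\text{for }t\le t_0\,.
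\]
Suppose that the maximum $m$ of $Q\chi$ is positive. Near a point where it is attained, $\phi:=-\e H-mW/\chi$ touches $\kappa_1$ from below. We compute at this point, in a principal frame, and abbreviate $\lambda:=1/(R\chi)$.

By \cite[Lemma 5]{BCD}, a smooth function touching $\kappa_1$ from below satisfies $\nabla\phi=\nabla A_{11}$ and
\[
\Delta\phi\le\Delta A_{11}-2\sum_{\kappa_j>\kappa_1}\frac{|\nabla A_{1j}|^2}{\kappa_j-\kappa_1}\,,
\]
and moreover $\nabla A_{1j}=0$ whenever $j>1$ and $\kappa_j=\kappa_1$. Since $(\partial_t-\Delta)A^i_j=|A|^2A^i_j$, it follows that
\[
(\partial_t-\Delta)\phi\ge|A|^2\kappa_1+G\,,\quad\text{where}\quad G:=|A|^{-1}\sum_{j>1}|\nabla A_{1j}|^2\,.
\]
That is, $(\partial_t-\Delta)(mW/\chi)\le|A|^2p-G$. Expand the left side, using $m/\chi=Q$ and $QH-p=aQ$, to obtain
\begin{equation}\label{eq:Q}
aQ|A|^2+G\le C\lambda^2p+4\lambda Q|\nabla H|\,.
\end{equation}

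We absorb the last term using the Codazzi equations. We have $\nabla A_{11}=\nabla\phi=-(\e+Q)\nabla H+v$, where $v:=p\nabla\chi/\chi$ and $|v|\le2\lambda p$. So
\[
\nabla_1A_{1j}=-(\e+Q)\nabla_jH+v_j\quad(j>1)\,,\qquad\sum_{j>1}\nabla_jA_{1j}=(1+\e+Q)\nabla_1H-v_1\,.
\]
Hence $Q|\nabla H|\le C\sqrt{|A|G}+C\lambda p$. Since $aQ\le p\le|A|$, \eqref{eq:Q} now gives $aQ|A|^2\le C\lambda^2|A|$, and therefore $a^2Q^2\le C\lambda^2$. Thus $Q(X_0,t_0)\le m\le C/(aR)$. Let $R\to\infty$ and then $\e\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
One implication is Corollary \ref{cor:easy}. For the other, normalize a two-sheeted solution as in Proposition \ref{prop:slab}. If $d\equiv+\infty$, we are in case (1). Otherwise $K_t\subset\Omega$ by Lemma \ref{lem:shallow} and $H>0$ by Proposition \ref{prop:meanconvex}. The exponential convergence to $\partial\Omega$ follows from $g^\pm_t\ge cg^\pm$ and interior estimates.

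By Proposition \ref{prop:convex}, each component of $K_t$ is closed, connected and locally convex, and hence convex. It remains to see that $K_t$ is connected. For $s<t$, the set $K_s\setminus\operatorname{int}K_t$ is the collar $F(\Sigma^n\times[s,t])$, so $K_s$ retracts onto $K_t$. Any two points of $K_t$ are joined by a segment in $K_s$ when $s$ is sufficiently negative, and therefore by a path in $K_t$.
\end{proof}

\section{Low entropy and uniqueness}\label{sec:entropy}

Consider a solution as in Theorem \ref{thm:entropy}, and let $\{a^-\le x\le a^+\}$ be the smallest horizontal slab containing it. Each blow-down is a self-similar integral Brakke flow supported in $\{x=0\}$. So it is this hyperplane with an integer multiplicity $m$, which equals the entropy. By the parity theorem, $m$ is even precisely when $\Sigma_t$ bounds a plate, as it does if it is compact. Hence $m\le2$.

By \eqref{eq:weighted}, $\int h(x)\rho_{X_0,t_0}\,d\mu_t$ is monotone when $h\ge0$ is convex. So, as $t\to-\infty$, the push-forwards of $\rho_{X_0,t_0}\mu_t$ by $x$ converge to a measure $\varsigma$ of mass $m$, which does not depend on the centre. Centring at a point $(x,y)$ of the solution gives $h(x)\le\int h\,d\varsigma$. Taking $h=\mathrm e^{\pm\lambda(x-a^\pm)}$ and letting $\lambda\to\infty$, we find $\varsigma(\{a^\pm\})\ge1$.

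If $a^-=a^+$, the solution is a hyperplane. Otherwise $m=2$ and $\varsigma=\delta_{a^-}+\delta_{a^+}$. So we may assume that the solution lies in $\overline\Omega$ and satisfies (A) and \eqref{eq:limit}. In case (iii) the axis of symmetry must be normal to the blow-down, and we take it to be $\{y=0\}$. We will verify the hypothesis of Lemma \ref{lem:decay}.

\begin{lemma}\label{lem:sum}
$\sum_{k\ge0}4^k\bar f(2^k)<\infty$.
\end{lemma}
\begin{proof}
Set $E_k:=2^{k(2-n)}\Ex_{-4^k}(\varphi_{2^k})_+$. Then $E_k\ge4^kf(2^k)$, and $E_k=O(2^k)$ by \eqref{eq:apriori}. By \eqref{eq:weighted} with $h=x^2$, the numbers
\[
\alpha_j:=\int_{-4^{j+1}}^{-4^j}\int|\nu'|^2\rho_{0,0}\,d\mu_t\,dt
\]
are summable.

Let $R=2^k$, and let $\psi(\cdot,t):=\Phi(\cdot,-t-R^2)*\varphi_R$ for $t\le-R^2$. Then
\[
\frac{|D\psi|^2}\psi+|D^2\psi|\le CR^n|t|^{-\frac n2-1}\varphi_{2\sqrt{-t}}\,.
\]
To see this, differentiate $\varphi_R$ when $-t\le2R^2$, and otherwise differentiate $\Phi$ and use the Cauchy--Schwarz inequality. Since $\psi$ solves the backward heat equation on $\R^n$, the first variation formula for $D\psi$ gives
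\begin{align*}
\frac d{dt}\Ex_t(\psi)&=\int\big(2\vec H\cdot D\psi-\psi H^2-D^2\psi(\nu',\nu')\big)\,d\mu_t\\
&\le CR^n|t|^{-\frac n2-1}\int\varphi_{2\sqrt{-t}}\,|\nu'|^2\,d\mu_t\,.
\end{align*}
Also $\Ex_t(\psi)\to0$ as $t\to-\infty$, because the blow-down is a double hyperplane.

For any $\theta>0$ and $4^j\le-t\le4^{j+1}$, we have $\varphi_{2\sqrt{-t}}\le C_\theta2^{nj}\rho_{0,0}+\theta\varphi_{2^{j+3}}$ on $\overline\Omega$. Integrating in time, and using \eqref{eq:T} and \eqref{eq:far} on the second term, we obtain for large $k$
\[
E_k\le\sum_{j\ge k}4^{k-j}\Big(C_\theta\alpha_j+C\theta\,4^j\exp(-2^{j/9})+C\theta E_{j+3}\Big)\,.
\]
For small $\theta$, the operator $(E_k)\mapsto\big(C\theta\sum_{j\ge k}4^{k-j}E_{j+3}\big)$ has norm at most $\frac12$, both on $\ell^1$ and for the norm $\sup_k2^{-k}|E_k|$. Iterating the inequality therefore shows that $(E_k)\in\ell^1$.
\end{proof}

The next lemma is the only place where (i), (ii) or (iii) is needed.

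\begin{lemma}\label{lem:regular}
Let $M\ge4$. Along any sequence $R\to\infty$ with $R^2\bar f(R)\log R\to0$, the scale $R/2$ is eventually $M$-regular.
\end{lemma}
\begin{proof}
For each $R$, choose any time $t_*\in[-R^2/4,-R^2/(4M^2)]$, and set $t_0:=t_*+1$ and
\[
P(y):=\int_{-R^2}^{t_*}\int|\nu'|^2\rho_{(0,y),t_0}\,d\mu_t\,dt\,.
\]
Applying \eqref{eq:far} with $r=r_0$ on unit time intervals gives
\begin{equation}\label{eq:log}
\int_{-R^2}^{t_*}\frac1{t_0-t}\int|\nu'|^2\varphi_R\,d\mu_t\,dt\le CR^n\bar f(R)\log R=o(R^{n-2})\,.
\end{equation}
For $1\le s\le R^2$, each of the following quantities is at most $CR^{2-n}s^{-1}\varphi_R(z)$:
\begin{gather*}
\sup_{|y|\le2R}\Phi(y-z,s)\quad(n=2)\,,\qquad\frac1R\int_R^{2R}\sup_{|y|=\varrho}\Phi(y-z,s)\,d\varrho\quad(n=3)\,,\\
R^{-n}\int_{B_{2R}}\Phi(y-z,s)\,dy\quad(\text{any }n)\,.
\end{gather*}
In case (i), \eqref{eq:log} therefore gives $\sup_{B_{2R}}P\to0$. In case (ii), it gives radii $\varrho\in[R,2R]$ with $\sup_{\partial B_\varrho}P\to0$. The same is true in case (iii), since $P$ is then radial.

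Consider any points $y\in\overline B_{2R}$ with $P(y)\to0$, and recall that $q=\pi^2/4-x^2$. By \eqref{eq:limit} and the area bounds, $\int q\rho_{(0,y),t_0}\,d\mu_{-R^2}\to0$. So, by \eqref{eq:weighted}, $\int q\rho_{(0,y),t_0}\,d\mu_t\to0$ uniformly for $t\in[-R^2,t_*]$. By \eqref{eq:clear}, the translates by $(y,t_*)$ eventually miss each compact subset of $\Omega\times(-\infty,0]$. Also $y\notin O_{t_*}$ by Lemma \ref{lem:far}. So the translates converge to $\partial\Omega$, by Lemma \ref{lem:smooth}. This settles case (i).

In the other cases, fix a large $L$. Eventually, for $t\in[t_*-2L,t_*]$, the hypersurface $\Sigma_t$ consists of two almost horizontal sheets near $\partial\Cy_\varrho$, and meets $\partial\Cy_\varrho$ in two spheres $S_t^\pm$.

\begin{claim}
The spheres $S_t^\pm$ lie in distinct components $N_t^\pm$ of $\Sigma_t\cap\overline\Cy_\varrho$.
\end{claim}
\begin{proof}
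Otherwise there is a path in $\Sigma_t\cap\Cy_\varrho$ from a point near $S_t^+$ to a point near $S_t^-$. Push it off $\Sigma_t$ in the direction $\nu$, which points up at one end and down at the other, and attach two vertical rays. The result is a proper curve in $\Cy_\varrho\setminus\Sigma_t$ running from $x=+\infty$ to $x=-\infty$. It links $S_t^+$ once. So $S_t^+$ is nonzero in $H_{n-1}(\Sigma_t;\mathbb Q)$, contrary to $b_{n-1}=0$.
\end{proof}

By transversality, $N_t^\pm$ depends smoothly on $t$. It projects onto $B_\varrho$, since its boundary projects onto $\partial B_\varrho$ with degree one. So its density ratios at scale $\sqrt L$, with centres in $(\overline\Omega\cap\Cy_{3R/4})\times[t_*-L,t_*]$, are at least $\mathrm e^{-\pi^2/4L}-o(1)$. The corresponding ratios of the flow $(\Sigma_t\cap\Cy_\varrho)\setminus N_t^\pm$ are then at most $1+\pi^2/4L+o(1)$. By Huisken's formula with a cutoff, the same bound holds at smaller scales, because $\partial\Cy_\varrho$ is at distance at least $R/4$.

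Every point of $\Sigma_{t_*}\cap\Cy_{2R/3}$ belongs to one of these two flows, so $|A|\le C/\sqrt L$ there by the local regularity theorem. Along geodesics we have $|x|\le\pi/2$ and $|x''|\le|A|$, which gives $|\nu'|^2\le C/\sqrt L$ in $\Cy_{R/2}$. So $\Sigma_{t_*}\cap\Cy_{R/2}$ is a union of graphs of small slope. There are at least two, by the claim, and at most two, by the entropy bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:entropy}]
For $\theta>0$, let $S_\theta$ be the set of $k\ge1$ with $k\,4^k\bar f(2^k)>\theta$. By Lemma \ref{lem:sum}, $\sum_{k\in S_\theta}1/k<\infty$, so $S_\theta$ has density zero. By Lemma \ref{lem:regular}, if $\theta$ is small then $2^{k-1}$ is $M_0$-regular for all large $k\notin S_\theta$. Since $M_0$ is a power of two, Lemma \ref{lem:decay} applies and gives $f(R)=O(R^{-3})$.

Lemma \ref{lem:regular} now shows that, for every $M$, all large scales are $M$-regular. By \eqref{eq:grad}, the solution is two-sheeted, and Theorem \ref{thm:main} applies.
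\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:unique}]
Since $b_{n-1}(S^n)=0$, Theorem \ref{thm:entropy} reduces the second case to the first. By Theorem \ref{thm:main}, the solution is convex and lies in a slab. Extend it to its extinction time and apply \cite[Theorem 1.2]{BLT1}.
\end{proof}

\end{document}
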